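\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thms}{Theorem}
\renewcommand{\thethms}{\Alph{thms}}
\newtheorem*{cndA}{Condition (A1)}
\newtheorem*{cndU}{Condition (U)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\bar\partial_b}
\newcommand{\dbar}{\bar\partial}
\newcommand{\boxb}{\Box_b}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The $\db$-Neumann problem on arbitrary real-analytic domains}
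\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32W10, 32V25, 32V40, 32S65}

\begin{abstract}
Let $M$ be the boundary of a bounded strictly pseudoconvex domain in $\C^{n+1}$, $n\ge3$. We determine all domains $\Omega\subset M$ with real-analytic boundary on which the $\db$-Neumann problem is well posed. The Kohn Laplacian is Fredholm in the degrees $1\le q\le n-2$ exactly when it is invertible in these degrees, and this happens exactly when the Levi forms of $\partial\Omega$ are proportional to one another. Characteristic points are allowed, and no CR defining function is assumed. The condition is necessary for smooth domains in every strictly pseudoconvex CR manifold. To prove that it is sufficient, we solve the Levi-flat Plateau problem for $\partial\Omega$ with no hypothesis on its topology or on its complex points.
\end{abstract}

\maketitle

\section{Introduction}\label{S:ID}

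On which domains $\Omega$ in a strictly pseudoconvex CR manifold $M^{2n+1}$ can the $\db$-Neumann problem be solved? For $\dbar$, the corresponding question is governed by the Levi form of the boundary. For $\db$, the known existence theorems start instead from a special defining function.

\begin{cndA}
There is a CR function $w$ such that $\Omega$ is defined by a function of $w$ and $\bar w$.
\end{cndA}

Domains of this kind carry Henkin's local homotopy formula \cite{Henkin} and the weighted Neumann problem in Kuranishi's embedding theorem \cite{Kuranishi}. Shaw \cite{Shaw1,Shaw2} obtained $L^p$ estimates and $L^2$ existence when the defining function is convex in $w$. Diaz \cite{Diaz} proved Sobolev estimates for a related problem when $\partial\Omega$ has no characteristic points. Hladky \cite{H1,H2} proved sharp Folland--Stein estimates on noncharacteristic domains satisfying (A1), provided that the Kohn Laplacian $\boxb$ has closed range. He also showed that $\boxb$ is Fredholm for $1\le q\le n-2$ on such domains when $M\subset\C^{n+1}$.

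That the shape of $\Omega$ matters has been known since Rosay's work \cite{Rosay}. As far as we know, however, it has remained open whether (A1) belongs to the problem or only to the methods, and whether characteristic points can obstruct existence. We answer both questions for real-analytic boundaries.

Near a noncharacteristic point, $S=\partial\Omega$ is a CR manifold of CR codimension two. It therefore has a pencil of Levi forms, one of which is the restriction of the Levi form of $M$. The right replacement for (A1) is pointwise.

\begin{cndU}
At each noncharacteristic point of $S$, every Levi form of $S$ is a multiple of the Levi form of $M$.
\end{cndU}

Our main result is the following.

\begin{thms}\label{A}
Let $D\subset\C^{n+1}$, $n\ge3$, be a bounded strictly pseudoconvex domain with smooth boundary $M$. Let $\Omega\subset M$ be a smoothly bounded domain whose boundary $S$ is a real-analytic submanifold of $\C^{n+1}$. The following are equivalent.
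\begin{enumerate}
\item[(a)] $\boxb$ is Fredholm on $L^2_{(0,q)}(\Omega)$ for all $1\le q\le n-2$.
\item[(b)] $\boxb$ has a bounded inverse on $L^2_{(0,q)}(\Omega)$ for all $1\le q\le n-2$.
\item[(c)] $S$ satisfies \textup{(U)}.
\item[(d)] $\Omega$ has a Levi-flat filling.
\end{enumerate}
\end{thms}

A Levi-flat filling is an open set $U$ in a neighborhood of $\overline D$ which cuts out $\Omega$ on $M$ and is given near each of its boundary points by $\im h<0$, where $h$ is holomorphic with at most an isolated critical point. Precise definitions are in Section~\ref{S:PS}. Nothing is assumed about the characteristic points, which may be degenerate or non-isolated.

Thus (A1) is forced locally, but not globally. For example, Theorem~\ref{A} applies to the domains $|z_1||z_2|^\alpha>c$ in the unit sphere. For irrational $\alpha>0$ they do not satisfy (A1); see Remark~\ref{R:dense}.

Theorem~\ref{A} combines three results. The first needs neither analyticity nor an embedding, and it treats each degree separately. Let $\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of the Levi form of a defining function of $\Omega$, relative to that of $M$. Condition (U) says that they are all equal.

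\begin{thms}\label{B}
Let $\Omega$ be a precompact, smoothly bounded domain with nonempty boundary in a smooth strictly pseudoconvex CR manifold of dimension $2n+1$. Let $1\le q\le n-2$. If $\boxb$ is Fredholm on $L^2_{(0,q)}(\Omega)$, then $\lambda_q=\lambda_{q+1}$ at every noncharacteristic boundary point. In particular, on an open dense set of such domains in the $C^\infty$ topology, $\boxb$ is Fredholm in none of these degrees.
\end{thms}

The second result is geometric.

\begin{thms}\label{C}
Let $D$, $\Omega$ and $S$ be as in Theorem~\ref{A}. If $S$ satisfies \textup{(U)}, then $\Omega$ has a Levi-flat filling, which is unique near $\overline D$. In particular, $S$ bounds a real-analytic Levi-flat hypersurface in $\overline D$ with finitely many singular points.
\end{thms}

Condition (U) is equivalent to the nonminimality of $S$ at its CR points, so Theorem~\ref{C} solves the Levi-flat Plateau problem in this setting. The problem was posed in higher dimensions by Dolbeault, Tomassini and Zaitsev \cite{DTZ}, who solved it when the complex points of $S$ are elliptic. See \cite{Dolbeault} for special hyperbolic points and \cite{FHYZ} for smoothness of the solution. Those papers allow smooth $S$, but they prescribe the complex points in a way that makes the CR orbits closed. Here the orbits may be dense and may have holonomy. Theorem~\ref{C} also contains Lins Neto's theorem \cite{LN} that $\C\mathbb P^n$ has no compact real-analytic Levi-flat hypersurface for $n\ge3$; see Remark~\ref{R:LN}.

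The third result is an existence theorem which needs no regularity of $\partial\Omega$. We call an open set \emph{fibred} if it is locally of the form $h^{-1}(G)$, with $h$ as above and $G\subset\C$ an arbitrary open set.

\begin{thms}\label{D}
Let $D$ and $M$ be as in Theorem~\ref{A}. Let $U$ be a fibred open set in a neighborhood of $\overline D$ with no singular point on $M$, and put $\Omega=M\cap U$. Let $1\le q\le n-2$ and $1<p\le\infty$. Then every $(0,q)$-form $f$ on $\Omega$ with $f,\db f\in L^p$ can be written as
\[
f=\db u+v,\qquad \|u\|_{L^p}\le C\|f\|_{L^p},\quad \|v\|_{L^p}\le C\|\db f\|_{L^p}.
\]
In particular $\db u=f$ is solvable in $L^p(\Omega)$ when $\db f=0$, and $\boxb$ has a bounded inverse on $L^2_{(0,q)}(\Omega)$.
\end{thms}

Theorem~\ref{B} is proved with concentrating forms, in the manner of Andreotti, Fredricks and Nacinovich \cite{AFN}. For Theorem~\ref{C} we continue a holomorphic foliation from $S$ into $D$. The main point is that a maximum principle along the leaves keeps them at a fixed distance both from the boundary of the domain of existence of the foliation and from its singularities of codimension two. Malgrange's Frobenius theorem \cite{Malgrange} then supplies first integrals. The idea of confronting a Levi-flat hypersurface with the singular set of its extended foliation comes from \cite{LN}.

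For Theorem~\ref{D} we first localize Henkin's kernel along the fibres of a single function $h$, with bounds that are uniform through characteristic points. We then move $M$ across $D$ in small steps. This is a version of Grauert's bump method in which exponential weights replace compactness and Runge approximation.

Two questions are not settled here. We do not know whether (U) is sufficient when $S$ is only $C^\infty$. We also do not study the regularity of solutions at the boundary beyond $L^p$.

\section{Basic Definitions}\label{S:PS}

Let $M$ be a smooth strictly pseudoconvex CR manifold of dimension $2n+1$ with contact form $\eta$. We always assume $n\ge3$ and write $N=n+1$. A $(0,q)$-form is a section of $\Lambda^q(T^{0,1}M)^*$. Norms are taken with respect to any smooth Hermitian metric and volume form; the choice affects none of our statements. The notation $A\lesssim B$ means $A\le CB$ with a uniform constant.

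Fix $1<p\le\infty$. For a precompact open set $\Omega\subset M$, let $\cD_q(\Omega)$ be the space of $(0,q)$-forms $f\in L^p(\Omega)$ whose distributional derivative $\db f$ lies in $L^p(\Omega)$. When $p=2$, this is the domain of the maximal operator $\db$. With $\db^*$ its Hilbert space adjoint, the Kohn Laplacian $\boxb=\db\db^*+\db^*\db$ is self-adjoint on its natural domain. The $\db$-Neumann problem is the problem of inverting it.

\begin{dfn}
The set $\Omega$ satisfies $(H_q)$ if there is a constant $C$ such that every $f\in\cD_q(\Omega)$ can be written as $f=\db u+v$ with $\|u\|\le C\|f\|$ and $\|v\|\le C\|\db f\|$. The norms are those of $L^p(\Omega)$.
\end{dfn}

Suppose now that $\Omega=\{\varrho<0\}$, with $d\varrho\ne0$ on $S=\partial\Omega$. A point $x\in S$ is \emph{characteristic} if $T_xS=\ker\eta_x$. The noncharacteristic points are dense in $S$, because a contact distribution has no integral hypersurface.

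Near a noncharacteristic point, $T^{1,0}S=T^{1,0}M\cap\C TS$ has rank $n-1$, and its real part $HS$ has codimension two in $TS$. A real $1$-form $\beta$ on $S$ which annihilates $HS$ has a Levi form $-i\,d\beta(Z,\overline W)$ on $T^{1,0}S$. This depends only on the value of $\beta$ at the point. We call $\beta$ \emph{null} if its Levi form vanishes. The Levi form of $\eta$ is definite, so (U) says that the null covectors form a line at each noncharacteristic point.

If $M=\{r=0\}\subset\C^N$ with $r$ strictly plurisubharmonic, extend $\varrho$ smoothly off $M$. The Levi forms of $S$ are then spanned by the complex Hessians of $\varrho$ and $r$, restricted to $T^{1,0}S$. We let $\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of the first relative to the second. Other choices of $\varrho$ and $r$ change them by an increasing affine map.

For abstract $M$ we use a \emph{formal embedding} at $x$. This consists of smooth functions $z_1,\dots,z_N$ with independent differentials such that each $\db z_j$ vanishes to infinite order at $x$. It exists by formal integrability and Borel's lemma. It maps a neighborhood of $x$ onto a hypersurface in $\C^N$ and preserves all Levi forms at $x$.

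\begin{dfn}
Let $U\subset W\subset\C^N$ be open sets and put $\Sigma=W\cap\partial U$. We say that $U$ is \emph{fibred} in $W$ if each $x\in\Sigma$ has a neighborhood in which $U=h^{-1}(G)$, where $G\subset\C$ is open, $h$ is holomorphic, and $dh\neq0$ except possibly at $x$. The point $x$ is \emph{singular} if $dh(x)=0$ for every such choice. We say that $U$ is \emph{Levi-flat} if $G$ can always be taken to be the lower half-plane.
\end{dfn}

The singular points form a closed discrete subset of $W$. Near a point outside $\Sigma$ we have $U=h^{-1}(G)$ trivially, with $h=z_1$ and $G=\C$ or $G=\emptyset$. The germs of Levi-flat open sets form a sheaf of sets, so a section over a closed set extends to a neighborhood of that set.

Let $D$ be a bounded strictly pseudoconvex domain with smooth boundary $M$. We fix a strictly plurisubharmonic Morse function $r$ near $\overline D$ with $D=\{r<0\}$ and $dr\ne0$ on $M$.

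\begin{dfn}
A \emph{Levi-flat filling} of $\Omega\subset M$ is a Levi-flat open set $U$ in a neighborhood of $\overline D$ such that $U\cap M=\Omega$ and $\Sigma\cap M=S$, and such that at each point of $S$ one can choose $h$ with $\im h|_M$ a local defining function for $\Omega$.
\end{dfn}

We often use the fact that a strictly plurisubharmonic function has no local maximum on an analytic set of positive dimension. We refer to it as the maximum principle.

\section{An obstruction at the boundary}\label{S:OB}

In this section $M$ is abstract, $S$ is smooth and $p=2$.

\begin{prop}\label{P:obstruction}
Let $1\le q\le n-2$. If $\lambda_q<\lambda_{q+1}$ at a noncharacteristic point $x\in S$, then $\boxb$ is not Fredholm on $L^2_{(0,q)}(\Omega)$.
\end{prop}

\begin{proof}
Take a formal embedding at $x$, with image $\{r=0\}$. Choose $\mu\in(\lambda_q,\lambda_{q+1})$ and replace the extension $\varrho$ by $\varrho-\mu r$. The complex Hessian of $\varrho$ on $T^{1,0}_xS$ now has $q$ negative and $n-1-q$ positive eigenvalues.

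The covectors $\partial\varrho$ and $\partial r$ are independent at $x$. So after a holomorphic change of coordinates we have $x=0$ and
\[
\varrho=\re z_n+L(z)+O(|z|^3),\qquad r=\re z_{n+1}+O(|z|^2).
\]
Here $L$ is Hermitian, and with $z'=(z_1,\dots,z_{n-1})$ we may assume that
\[
L(z',0,0)=-\sum_{j\le q}|z_j|^2+\sum_{q<j<n}|z_j|^2 .
\]
Use $\varrho$, $z'$ and $y=(\im z_n,\im z_{n+1})$ as coordinates on $M$. For a large constant $A$ put
\begin{align*}
\phi&=z_n-A\sum_{j\le q}|z_j|^2+A(z_n^2+z_{n+1}^2),\\
\psi&=2\varrho-z_n-A\sum_{q<j<n}|z_j|^2+A(z_n^2+z_{n+1}^2).
\end{align*}
On $M$, modulo $O(|\varrho||z|+|z|^3)$, we have
\begin{align*}
\re\phi&\equiv\varrho-L(z',iy)-A\sum_{j\le q}|z_j|^2-A|y|^2,\\
\re\psi&\equiv\varrho+L(z',iy)-A\sum_{q<j<n}|z_j|^2-A|y|^2,\\
\phi+\psi&\equiv2\varrho-A|z'|^2-2A|y|^2 .
\end{align*}
For large $A$ the quadratic forms in the first two lines are negative definite. Hence on $\overline\Omega$, near $0$,
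\begin{equation}\label{E:decay}
\re\phi,\ \re\psi\le-c(|\varrho|+|z|^2).
\end{equation}

Choose $1$-forms $\omega_j$ which annihilate $T^{0,1}M$ and agree with $dz_j$ to infinite order at $0$, and put $\omega=\omega_1\wedge\dots\wedge\omega_{n+1}$. Let $\chi$ be a cutoff with small support which equals $1$ near $0$. For $k\to\infty$ define
\begin{align*}
f_k&=k^{(n+1)/2}\chi e^{k\phi}\,\db\bar z_1\wedge\dots\wedge\db\bar z_q,\\
g_k&=k^{(n+1)/2}\chi e^{k\psi}\,d\bar z_{q+1}\wedge\dots\wedge d\bar z_{n-1}\wedge d\varrho\wedge\omega .
\end{align*}
By \eqref{E:decay}, both are bounded in $L^2(\Omega)$, and $f_k\to0$ weakly.

Up to terms vanishing to infinite order at $0$, the form $\db\phi$ is a combination of the $1$-form factors of $f_k$, and $d\psi$ is a combination of those of $g_k$. The form $d\omega$ also vanishes to infinite order. By \eqref{E:decay} it follows that $\db f_k\to0$ and $dg_k\to0$ in $L^2(\Omega)$.

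The product $f_k\wedge g_k$ is a well-defined form of top degree. It equals $k^{n+1}\chi^2e^{k(\phi+\psi)}$ times a fixed smooth form which is nonzero at $0$. Rescale $\varrho$ by $k$ and $(z',y)$ by $\sqrt k$. Dominated convergence gives
\begin{equation}\label{E:pair}
\lim_{k\to\infty}\int_\Omega f_k\wedge g_k\ne0 .
\end{equation}

Since $g_k$ contains the factor $d\varrho$, we have $d(\vartheta(\varrho)g_k)=\vartheta(\varrho)\,dg_k$ for every function $\vartheta$. Let $\vartheta(\varrho)$ run through cutoffs which vanish near $S$ and increase to $1$ in $\Omega$. Since $g_k$ also contains the factor $\omega$, we obtain
\[
\int_\Omega\db u\wedge g_k=\pm\int_\Omega u\wedge dg_k\qquad\text{for all }u\in\cD_{q-1}(\Omega).
\]
If $\boxb$ were Fredholm, Lemma~\ref{L:hilbert} would give $f_k=\db u_k+v_k+\Pi f_k$, with $u_k$ bounded, $v_k\to0$, and $\Pi$ of finite rank. Then $\Pi f_k\to0$, so $\int_\Omega f_k\wedge g_k\to0$. This contradicts \eqref{E:pair}.
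\end{proof}

\section{Normalization}\label{S:NL}

In this section and the next, $D$, $\Omega$ and $S$ are as in Theorem~\ref{A}, and (U) holds. We first recover (A1) near each point of $S$. We need the following theorem.

\begin{thm}[Malgrange \cite{Malgrange}]\label{T:malgrange}
Let $\beta$ be a germ of a holomorphic $1$-form with $\beta\wedge d\beta=0$, whose zero set has codimension at least three. Then $\beta=g\,dH$ for holomorphic germs $g$ and $H$, with $g$ nonvanishing.
\end{thm}

\begin{lem}\label{L:frobenius}
A nonvanishing null $1$-form $\beta$ on an open set of noncharacteristic points of $S$ satisfies $\beta\wedge d\beta=0$.
\end{lem}

\begin{proof}
The restriction of $d\beta$ to $HS$ vanishes. Its $(1,1)$ part vanishes because $\beta$ is null, and its other parts vanish because $T^{1,0}S$ is involutive. Hence $d\beta=\beta\wedge\alpha+\eta\wedge\alpha'$ for some $1$-forms $\alpha$ and $\alpha'$.

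Differentiating and restricting to $HS$ gives $d\eta\wedge\alpha'=0$ there. The form $d\eta$ is symplectic on $HS$, which has rank $2n-2\ge4$. So $\alpha'$ vanishes on $HS$ and is a combination of $\beta$ and $\eta$.
\end{proof}

In particular (U) implies that $S$ is nonminimal at its noncharacteristic points. Conversely, the conormal of a CR orbit of codimension one is null.

At characteristic points, the next lemma is a holomorphic flattening theorem. Earlier theorems of this type, which restrict the quadratic part of $S$, are in \cite{HY,FH}. The extension step in our proof is a special case of the main theorem of \cite{LNR}; we include a short argument.

\begin{lem}\label{L:local}
Near each $x\in S$ there is a holomorphic function $h$ such that $\im h|_M$ is a defining function for $\Omega$. The germ of the set $\{\im h<0\}$ at $x$ does not depend on the choice of $h$.
\end{lem}

\begin{proof}
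It suffices for existence to find $h$ which is real on $S$ and has $d\im h\ne0$ on $T_xM$, since we may change the sign of $h$.

\emph{Noncharacteristic points.} The line of null covectors is real-analytic. By Lemma~\ref{L:frobenius} it is spanned by the differential of a real-valued, real-analytic function. This function is CR on the generic submanifold $S$, so it extends to a holomorphic function $h$.

If $d\im h$ vanished on $T_xM$, then $d\re h$ would be a multiple of $\eta$ on $T_xM$. This is impossible, because $\eta$ is not null.

\emph{Characteristic points.} Choose affine coordinates $(z,w)\in\C^n\times\C$ with $x=0$, $T_0S=\{w=0\}$ and $T_0M=\{\im w=0\}$. Then $S$ is a graph $w=F(z,\bar z)$, where $F=F_1+iF_2=O(|z|^2)$. The complex Hessian of $F_2$ is definite, so the matrix $(F_{z_j\bar z_k})$ is invertible.

Regard $\zeta=\bar z$ as an independent variable, so that $\partial=d_z$ and $\dbar=d_\zeta$. The sets $\{\dbar F=0\}$ and $\{\partial\bar F=0\}$ have codimension $n$ in $\C^{2n}$.

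At noncharacteristic points $HS=\ker\dbar F$, and the Levi forms of $S$ are spanned by the complex Hessians of $F_1$ and $F_2$. So (U) says that
\begin{equation}\label{E:a}
(\partial\dbar F_1+a\,\partial\dbar F_2)\wedge\dbar F\wedge\partial\bar F=0
\end{equation}
for a real number $a$ depending on the point. The two $4$-forms in \eqref{E:a} are proportional at real points, hence on all of the complexification.

Since $\partial\dbar F_2$ has rank $n\ge3$, the form $\partial\dbar F_2\wedge\dbar F\wedge\partial\bar F$ is nonzero wherever both $\dbar F$ and $\partial\bar F$ are. Thus $a$ extends holomorphically off a set of codimension $n$, and then across that set.

Now put
\[
\beta=(a+i)\dbar F+(a-i)\partial\bar F .
\]
This is a real form which annihilates $HS$. On $HS$ we have $d\beta=2i(\partial\dbar F_1+a\,\partial\dbar F_2)=0$, so $\beta$ is null. By Lemma~\ref{L:frobenius} and analytic continuation, $\beta\wedge d\beta=0$. The complex zero set of $\beta$ has codimension at least $n$.

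Apply Theorem~\ref{T:malgrange}, normalize $g(0)=1$, and take real parts. We obtain a real-valued, real-analytic function $H$ with $dH=b\beta$ and $b(0)=1$. In particular
\begin{equation}\label{E:H}
\dbar H=b\,(a+i)\,\dbar F .
\end{equation}

We claim that $H=h(z,F)$ for a holomorphic function $h$. Put $y_j=F_{\zeta_j}$. Then $(y,\zeta)$ are coordinates on $\C^{2n}$, and we let $\Delta_s$ be the polydisc of radius $s$ in these coordinates.

Suppose that $u$ is holomorphic on $\Delta_s$ and $\dbar u\wedge\dbar F=0$. The quotients $u_{\zeta_j}/y_j$ agree. They define a holomorphic function $Xu$ off $\{y=0\}$, and hence on $\Delta_s$. We have $\dbar u=Xu\,\dbar F$, and therefore $\dbar(Xu)\wedge\dbar F=0$. So $X$ can be iterated.

Fix a small $s_0$. Cauchy's estimate and the maximum modulus principle in $y_1$ give
\[
\sup_{\Delta_{s-\e}}|Xu|\le C\e^{-1}\sup_{\Delta_s}|u|\qquad(s_0\le s-\e<s\le2s_0).
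\]
Thus $|X^kH|\le(Ck)^k$ on $\Delta_{s_0}$ for $k\ge1$, and the series
\[
h=\sum_{k\ge0}\frac{(X^kH)(z,\zeta)}{k!}\,\bigl(w-F(z,\zeta)\bigr)^k
\]
converges near the origin. Its differential in $\zeta$ telescopes to zero. So $h=h(z,w)$, and clearly $h(z,F)=H$.

This function is real on $S$. By \eqref{E:H} we have $h_w(0)=a(0)+i$, so the derivative of $\im h$ in the direction $\re w$ is nonzero.

\emph{Uniqueness.} Let $h$ and $\tilde h$ be two such functions. At noncharacteristic points their differentials restrict to null covectors on $S$, so they are proportional. As $S$ is generic there, $dh\wedge d\tilde h\equiv0$.

Hence $\tilde h=\varphi(h)$ with $\varphi$ holomorphic and $\varphi'\ne0$. The function $\varphi$ is real on $h(S)$, which contains intervals, so it is real on the real axis. Finally $\varphi'>0$ there, since both functions define $\Omega$.
\end{proof}

Assign this germ to each point of $S$, the full germ to each point of $\Omega$, and the empty germ to the other points of $M$. This is a continuous section over $M$ of the sheaf of Levi-flat open sets. So for some $\e_0>0$ it extends to a Levi-flat open set $U$ in $\{|r|<\e_0\}$. We take $\e_0$ so small that $D^+=\{r<\e_0\}$ is precompact in the domain of $r$.

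\section{Continuation of the foliation}\label{S:FN}

Put $W_t=\{t<r<\e_0\}$. We shall extend $U$ to $W_t$ for smaller and smaller $t$. Besides Theorem~\ref{T:malgrange}, we use three classical results.

\begin{itemize}
\item[(LO)] (Levi, Oka; see \cite{JP}.) The Riemann domain of existence of a finite family of meromorphic germs over $\C^N$ is pseudoconvex. Hence minus the logarithm of its boundary distance is plurisubharmonic.
\item[(AG)] (Andreotti--Grauert \cite[Proposition 12, Th\'eor\`eme 10]{AG}.) Let $r$ be strictly plurisubharmonic near $x\in\C^N$, $N\ge3$, and put $K=\{r\le r(x)\}$. Then $x$ has arbitrarily small neighborhoods $P$ such that $H^1(P\setminus K,\cO)=0$ and every holomorphic function on $P\setminus K$ extends uniquely to $P$.
\item[(KM)] (Milnor \cite{Milnor}, Kato--Matsumoto \cite{KM}.) Let $h$ be holomorphic near $x$, with $h(x)=0$ and with critical set of codimension at least two. Then $x$ has arbitrarily small neighborhoods $B(x,\e)\cap\{|h|<\e'\}$ in which every fibre of $h$ is connected.
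\end{itemize}

\begin{lem}\label{L:unique}
Two Levi-flat open sets near $x$ which agree on $\{r>r(x)\}$ have the same germ at $x$. Consequently $U$ has at most one Levi-flat extension to each $W_t$.
\end{lem}

\begin{proof}
The first statement is clear if $x$ lies on neither boundary. Suppose that the first set is $\{\im h<0\}$ with $h(x)=0$. By the maximum principle, the component of $h^{-1}(0)$ through $x$ contains points $y$, arbitrarily close to $x$, with $r(y)>r(x)$. So $x$ is also a boundary point of the second set, which we write as $\{\im\tilde h<0\}$.

Near $y$, both functions are submersions which define the same set. So $\tilde h=\varphi(h)$ there, where $\varphi$ is real on the real axis and $\varphi'(0)>0$. This identity continues along the fibre to $x$, which proves the first statement. The second follows by applying the first on the highest level of $r$ at which two extensions could differ.
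\end{proof}

From now on suppose that $U$ has been extended to $W_t$, where $t\le-\e_0$. Put $\Sigma=W_t\cap\partial U$ and $K=\{r\le t\}$.

Near $y\in\Sigma$ write $U=\{\im h<0\}$. The \emph{Gauss map} $\gamma_y=[h_{z_1}:\dots:h_{z_N}]$ is a germ of a meromorphic map to $\C\mathbb P^n$. It does not depend on $h$, since it gives the complex tangent spaces of $\Sigma$. It has at most an isolated point of indeterminacy. The next lemma is the key to Theorem~\ref{C}.

\begin{lem}\label{L:radius}
There is $R>0$ such that, for every $y\in\Sigma\cap\overline D$, the germ $\gamma_y$ extends to a meromorphic map on $B(y,R)$ whose indeterminacy set has codimension at least three.
\end{lem}

\begin{proof}
Fix $y_0\in\Sigma\cap\overline D$. The compact set $K$ is holomorphically convex in $D^+$. So there is $F\in\cO(D^+)$ which vanishes at $y_0$ and has no zero on $K$. The set
\[
Y=\Sigma\cap\overline D\cap\{F=0\}
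\]
is compact, and $Y\cap M\subset S$. Through each $y\in Y\cap D$ passes an analytic germ contained in $Y$ of dimension at least $N-2\ge2$, namely $\{h=h(y),\ F=0\}$.

For $y\in\Sigma$, let $R(y)$ be the largest radius, not exceeding $1$, of a ball about $y$ to which $\gamma_y$ extends meromorphically. Near a given point of $\Sigma$, it is the boundary distance in the domain of existence of $\gamma$, truncated at $1$. So it is continuous, and by (LO) the function $-\log R(y)$ is plurisubharmonic on the germs just described.

For $s>0$, the maximum of $-\log R(y)+s|y|^2$ over $Y$ is therefore attained on $S$. Letting $s\to0$ gives
\[
R(y_0)\ge R_0:=\min_{y\in S}R(y)>0 .
\]
The number $R_0$ does not depend on $y_0$.

For $y\in\Sigma\cap\overline D$, let $Z_y\subset B(y,R_0)$ be the union of the components of codimension two of the indeterminacy set of the extended map. Then $y\notin Z_y$. For nearby points $y$, the sets $Z_y$ agree on their common domain. So
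\[
d(y)=\min\{\dist(y,Z_y),R_0/2\}
\]
is positive and continuous. We claim that $d(y_0)\ge R:=\min_Sd$, which will prove the lemma.

Suppose not, and consider the function
\[
\Psi(y,y')=-\log|y'-y|+s|y|^2
\]
on the compact set of pairs with $y\in Y$, $y'\in Z_y$ and $|y'-y|\le R_0/2$. For small $s>0$, its maximum is attained at a pair $(y_1,y_1')$ with $y_1\in D$ and $|y_1'-y_1|<R_0/2$.

Near this pair, our compact set contains the product of a germ of dimension at least $2$ with $Z_{y_1}$. The product has dimension at least $N$. Imposing the $N-1$ linear equations $y'-y\in\C\cdot(y_1'-y_1)$ leaves an analytic set of positive dimension. So it contains a nonconstant holomorphic disc centered at $(y_1,y_1')$.

On this disc $\log|y'-y|$ is harmonic, so $\Psi$ is subharmonic. It has a maximum at the center and is therefore constant. Then $|y|^2$ is harmonic, so $y$ is constant. Then $|y'-y|$ is constant, so $y'$ is constant. This is a contradiction.
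\end{proof}

\begin{lem}\label{L:fibres}
Let $r(x)=t$. Let $h$ be holomorphic near $x$, with $h(x)=0$ and with critical set of codimension at least two. Then $x$ has arbitrarily small neighborhoods $P'\subset P$ with the following property. If $e\colon P\setminus K\to\{0,1\}$ is locally constant on each fibre of $h$, then $e$ is constant on $h^{-1}(c)\cap P'\setminus K$ for each $c$.
\end{lem}

\begin{proof}
Choose $P$ by (AG), and then $P'\subset P$ by (KM). Fix $c$. Extend the restriction of $e$ to $h^{-1}(c)$ to a smooth function $\tilde e$ on $P\setminus K$ which is locally constant near that fibre. The form $\dbar\tilde e/(h-c)$ is smooth and closed, so it equals $\dbar v$ for a smooth function $v$.

The functions $\varphi=\tilde e-(h-c)v$ and $(\varphi^2-\varphi)/(h-c)$ are holomorphic on $P\setminus K$. Both extend to $P$. Thus $\varphi$ takes only the values $0$ and $1$ on $h^{-1}(c)\cap P$, and it is constant on the connected set $h^{-1}(c)\cap P'$.
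\end{proof}

\begin{prop}\label{P:extend}
The set $U$ has a Levi-flat extension to a neighborhood of each point $x$ with $r(x)=t$.
\end{prop}

\begin{proof}
If $x\notin\overline\Sigma$, the indicator function of $U$ is locally constant on the complement of $K$ near $x$. By (AG) it is constant there, and we are done. So let $x\in\overline\Sigma$. Take $R$ as in Lemma~\ref{L:radius}, and so small that $B(x,R)\subset D$.

\emph{Step 1: there are finitely many sheets.} For $y\in\Sigma\cap\overline B(x,R/3)$, the germ $\gamma_y$ extends to $B(x,R/2)$. The extension is locally constant as a function of $y$. Call a set of points $y$ with the same extension a \emph{sheet}. The sheets are relatively open and closed, and they partition $\Sigma\cap\overline B(x,R/3)$.

Choose $c>0$ such that $r-c|\cdot|^2$ is strictly plurisubharmonic on $B(x,R)$. Suppose that a sheet contains a point $y$ with $|y-x|\le R/6$. The part of the sheet where $r-c|\cdot-y|^2\ge r(y)$ is compact, because $r(y)>t$. By the maximum principle, the maximum of $r-c|\cdot-y|^2$ on the sheet is attained on $\partial B(x,R/3)$. So the sheet meets the compact set
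\[
\Sigma\cap\partial B(x,R/3)\cap\{r\ge t+cR^2/36\}.
\]
Only finitely many sheets do so. Thus, close to $x$, the set $\Sigma$ is the disjoint union of finitely many sheets $\Sigma_1,\dots,\Sigma_m$, each of which accumulates at $x$.

\emph{Step 2: there is only one sheet.} Near $x$, the Gauss map of $\Sigma_i$ is represented by a holomorphic $1$-form whose zero set has codimension at least three. This form is integrable by analytic continuation. By Theorem~\ref{T:malgrange}, the Gauss map is $[dh_i]$, where $h_i(x)=0$ and the critical set of $h_i$ has codimension at least three.

Near a point of $\Sigma_i$ write $U=\{\im h<0\}$. Then $dh\wedge dh_i=0$, so $h$ is locally constant on the fibres of $h_i$. Hence the indicator function of $\Sigma_i$ is locally constant on these fibres outside $K$. Apply Lemma~\ref{L:fibres} to $h_i$.

Let $y_k\in\Sigma_i$ tend to $x$, and let $y\in h_i^{-1}(0)\cap P'\setminus K$. Since $h_i$ is open, there are points $y_k'\to y$ with $h_i(y_k')=h_i(y_k)$. They lie in $\Sigma_i$ by Lemma~\ref{L:fibres}, and so does $y$. Thus
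\begin{equation}\label{E:central}
h_i^{-1}(0)\setminus K\subset\Sigma_i\qquad\text{near }x .
\end{equation}

For $i\ne j$, the set $\{h_i=h_j=0\}$ has positive dimension at $x$. By the maximum principle it has points outside $K$ arbitrarily close to $x$. This contradicts the disjointness of the sheets. So $m=1$.

\emph{Step 3: the extension.} The critical set of $h_1$ lies in $h_1^{-1}(0)$ near $x$. If it had positive dimension at $x$, a piece of positive dimension would lie outside $K$, and hence in $\Sigma$ by \eqref{E:central}. But the Gauss map has only isolated points of indeterminacy along $\Sigma$. So $h_1$ has at most an isolated critical point at $x$.

As in Step 2, the indicator function of $U$ is locally constant on the fibres of $h_1$ outside $K$. By Lemma~\ref{L:fibres} it is constant on each set $h_1^{-1}(c)\cap P'\setminus K$.

Pick $y\in h_1^{-1}(0)\cap P'\setminus K$ close to $x$. Then $y\in\Sigma$ and $dh_1(y)\ne0$. So near $y$ we have $U=\{\im\varphi(h_1)<0\}$, where $\varphi$ is holomorphic and $\varphi'(0)\ne0$. Every fibre $h_1^{-1}(c)$ with $c$ small passes close to $y$. Hence $U=\{\im\varphi(h_1)<0\}$ outside $K$ in a neighborhood of $x$. The right-hand side is the required extension.
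\end{proof}

\section{Estimates along the fibres}\label{S:TV}

We now turn to Theorem~\ref{D}, starting with a local model. Let $B\subset\C^N$ be a ball, and suppose that $r=\kappa+\re b$. Here $\kappa$ is smooth with positive definite real Hessian on $\overline B$, and $b$ is holomorphic near $\overline B$. If $r>0$ on $\partial B$ and $dr\ne0$ on $M=\{r=0\}$, we call $M$ a \emph{model hypersurface}. In this section $r$ and $M$ have this meaning.

\begin{prop}\label{P:model}
Let $h$ be holomorphic near $\overline B$, with $dh\ne0$ at each point of the model hypersurface $M$. For every open set $G\subset\C$ and $1\le q\le n-2$, the set $M\cap h^{-1}(G)$ satisfies $(H_q)$.
\end{prop}

We use the notation of \cite{Andersson} for Cauchy--Fantappi\`e forms. Let $e_1,\dots,e_N$ be symbols which anticommute with one another and with all $d\bar\zeta_j$ and $d\bar z_j$. Let $\delta$ be the antiderivation with $\delta e_j=\zeta_j-z_j$, and put $\nabla=\delta-\dbar$, where $\dbar$ acts in both variables. Write $[X]$ for the coefficient of $e_1\wedge\dots\wedge e_N$ in $X$. Then $[\nabla X]=-\dbar[X]$.

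For a holomorphic function $g$ put
\[
\mathsf Hg=\sum_je_j\int_0^1g_{z_j}\bigl(z+s(\zeta-z)\bigr)\,ds,
\]
so that $\delta\mathsf Hg=g(\zeta)-g(z)$. Define
\[
P(\zeta,z)=\sum_j\kappa_{\zeta_j}(\zeta)e_j+\tfrac12\mathsf Hb,\qquad P^*(\zeta,z)=P(z,\zeta),\qquad\Phi=\delta P,\qquad\Phi^*=\delta P^*.
\]
Then $P$ is holomorphic in $z$, and $P(z,z)=\sum r_{z_j}e_j$. Convexity gives
\[
2\re\Phi\ge r(\zeta)-r(z)+c|\zeta-z|^2 .
\]
Since $\Phi-\Phi^*=O(|\zeta-z|^2)$, on $M\times M$ the quantities $|\Phi|$ and $|\Phi^*|$ are comparable, and both dominate $|\zeta-z|^2$. Off the diagonal, the forms
\[
u^+=\sum_{k\ge1}\frac{P\wedge(\dbar P)^{k-1}}{\Phi^k},\qquad u^-=\sum_{k\ge1}\frac{P^*\wedge(\dbar P^*)^{k-1}}{(\Phi^*)^k}
\]
satisfy $\nabla u^\pm=1$. Note that $u^+$ contains no $d\bar z_j$, and $u^-$ contains no $d\bar\zeta_j$.

A kernel $K$ of total degree $n-1$ in $d\bar\zeta$ and $d\bar z$ acts on forms on $M$ by
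\[
Kf(z)=c\int_Mf(\zeta)\wedge K(\zeta,z)\wedge d\zeta_1\wedge\dots\wedge d\zeta_N,
\]
with the usual normalizing constants and signs. The part of $K$ of degree $j$ in $d\bar z$ maps $(0,j+1)$-forms to $(0,j)$-forms. Henkin's formula \cite{Henkin,HP} states that, for a Leray map $P$ with the above properties, the kernel $K_0=[u^+\wedge u^-]$ satisfies
\begin{equation}\label{E:henkin}
f=\db K_0f+K_0\db f
\end{equation}
for smooth $(0,q)$-forms on $M$ with $1\le q\le n-1$. This is an identity for the current $\dbar K_0$ on $M\times M$. It remains true if we add $\dbar W$ to $K_0$, for any smooth kernel $W$.

Let $\sigma(z)$ be the norm of $dh$ on $T^{1,0}_zM$. This function is Lipschitz and is comparable to $|\partial h\wedge\partial r|$. It vanishes where the fibres of $h$ are tangent to $M$. All the difficulty caused by such points is contained in the next lemma.

\begin{lem}\label{L:volume}
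Uniformly for $z\in M$, $c\in\C$, $\e>0$ and $s$ in a bounded interval $(0,s_1]$,
\[
\vol\{\zeta\in M:|\Phi(\zeta,z)|\le s^2,\ |h(\zeta)-c|\le\e\}\lesssim\frac{\e^2s^{2n}}{(\sigma(z)+s)^2}.
\]
\end{lem}

\begin{proof}
By a finite covering we may assume that $s$ is small. Choose unitary coordinates $(\xi_0,\xi')\in\C\times\C^n$ centered at $z$ in which
\[
M=\{\xi_0=t+i\varphi(\xi',t)\},\qquad h=h(z)+a\xi_0+\sigma\xi_1+Q(\xi)+O(|\xi|^3).
\]
Here $t$ is real, $\varphi$ vanishes to second order, $\sigma=\sigma(z)$, and $Q$ is a holomorphic quadratic form. The complex Hessian of $\varphi(\xi',0)$ at $0$ is uniformly positive. The set $|\Phi|\le s^2$ lies in a box $|\xi'|\lesssim s$, $|t|\lesssim s^2$.

Suppose first that $\sigma\ge C_1s$, where $C_1$ is large. Fix $t$ and $\xi_2,\dots,\xi_n$. As a function of $\xi_1$ on a disc of radius $O(s)$, $h$ has differential $\sigma\,d\xi_1+O(s)$. So it expands distances by at least $\sigma/2$, and the set $|h-c|\le\e$ has area $O(\e^2/\sigma^2)$. Integrating over the other variables gives the bound $\e^2s^{2n}/\sigma^2$.

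Suppose next that $\sigma<C_1s$. Since $dh\ne0$ and $s$ is small, $|a|$ is bounded below. Write $(h-h(z))/a=g_1+ig_2$. For $|\xi'|+|t|\lesssim s$ we have
\[
\partial_tg_1=1+O(s),\qquad\partial_tg_2=O(s),\qquad\nabla_{\xi'}g_1=O(s).
\]
So we may use $(\xi',g_1)$ as coordinates. In them, the real Hessian of $g_2$ with respect to $\xi'$ is within $O(s)$ of the Hessian $\mathcal Q$ at $0$ of
\[
\varphi(\xi',0)+\im\bigl(Q(0,\xi')/a\bigr).
\]

The second term is pluriharmonic, so $\mathcal Q(v)+\mathcal Q(iv)\ge2c_0|v|^2$ for some $c_0>0$. The eigenvectors of $\mathcal Q$ with eigenvalue less than $c_0$ therefore span a subspace which contains no complex line. That subspace has real dimension at most $n$. Hence there is a real $2$-plane on which $\mathcal Q\ge c_0$, and $g_2$ is uniformly convex on the discs parallel to it.

For a uniformly convex function on a disc, the preimage of an interval of length $O(\e)$ has area $O(\e)$. Indeed, in polar coordinates about its minimum, its radial derivative is at least a constant times the radius. Integrating over $g_1$ in an interval of length $O(\e)$, and over the remaining $2n-2$ variables, gives the bound $\e^2s^{2n-2}$.
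\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:model}]
Put $H=h(\zeta)-h(z)$ and $\mathsf h=\mathsf Hh$. Let $\vartheta$ be a fixed smooth function of $|H|/\e$, equal to $1$ for $|H|\le\e/2$ and to $0$ for $|H|\ge\e$. Set
\[
w=(1-\vartheta)\frac{\mathsf h}H,\qquad g=1-\nabla w=\vartheta-\dbar\vartheta\wedge\frac{\mathsf h}H .
\]
The form $w$ vanishes near the diagonal, so $W=[w\wedge u^+\wedge u^-]$ is smooth on $M\times M$. Applying $\nabla$ to $w\wedge u^+\wedge u^-$ gives
\begin{equation}\label{E:kernel}
K_\e:=K_0+\dbar W=[g\wedge u^+\wedge u^-]-[w\wedge u^+]+[w\wedge u^-].
\end{equation}
Thus \eqref{E:henkin} holds with $K_\e$ in place of $K_0$.

The second term on the right of \eqref{E:kernel} has degree $0$ in $d\bar z$, and the third has degree $n-1$. In degree $q$, formula \eqref{E:henkin} uses the parts of degrees $q-1$ and $q$. So the third term never occurs. Moreover, the part of $K_\e$ which acts on $\db f$ comes from the first term alone, and it is supported where $|H|\le\e$.

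We claim that the first two terms define operators on $L^p(M)$ with norms bounded independently of $\e$. Write $\ell=|\zeta-z|$ and $\sigma=\sigma(z)$. We have
\[
|P-P^*|\lesssim\ell,\qquad|\mathsf h\wedge P|\lesssim\sigma+\ell,\qquad|\db\vartheta|\lesssim(\sigma+\ell)/\e .
\]
Only tangential parts of the kernels matter. These are bounded by a constant times
\begin{equation}\label{E:majorant}
\frac{\ell}{|\Phi|^{n+1}}+\frac{\ell\,(\sigma+\ell)^2}{\e^2|\Phi|^n}\,\mathbf 1_{|H|\le\e}+\frac{\sigma+\ell}{|H||\Phi|^n}.
\end{equation}

Fix $z$ and integrate over the shell $s^2/4<|\Phi|\le s^2$, on which $\ell\lesssim s$. The shell has volume $O(s^{2n+2})$, so the first term contributes $O(s)$. By Lemma~\ref{L:volume}, so does the second.

For the third term, note that $|H|\lesssim s(\sigma+s)$ on the shell. Summing Lemma~\ref{L:volume} over dyadic values of $|H|$ shows that the integral of $1/|H|$ over the shell is $O(s^{2n+1}/(\sigma+s))$. So the third term also contributes $O(s)$.

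Summing over dyadic $s$ bounds the integral of \eqref{E:majorant} in $\zeta$. Up to constants, \eqref{E:majorant} is symmetric in $\zeta$ and $z$. Schur's test now proves the claim. By Friedrichs' lemma, \eqref{E:henkin} for $K_\e$ extends to $\cD_q(M)$.

Let $\Omega=M\cap h^{-1}(G)$ and $f\in\cD_q(\Omega)$. We may assume that $G$ is bounded. Put $G_\e=\{c\in G:\dist(c,\partial G)>\e\}$. Choose $\chi_0\in C_c^\infty(G)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $G_\e$, and put $\chi=\chi_0(h)$. Then $\chi f\in\cD_q(M)$, so
\[
\chi f=\db K_\e(\chi f)+K_\e(\chi\,\db f)+K_\e(\db\chi\wedge f).
\]
By the support property, the last term vanishes on $h^{-1}(G_{2\e})$. As $\e\to0$, let $u$ and $v$ be weak$^*$ limits of $K_\e(\chi f)$ and $K_\e(\chi\,\db f)$ along a subsequence. Then $f=\db u+v$ on $\Omega$, with the required estimates.
\end{proof}

\section{Moving the hypersurface}\label{S:MN}

The next lemma shows that $(H_q)$ survives a small modification of the hypersurface, provided that the modified part lies in a hypersurface on which $(H_q)$ is known.

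\begin{lem}\label{L:move}
Let $M$, $M'$ and $\tilde M$ be compact real hypersurfaces in $\C^N$, possibly empty. Let $U\subset\C^N$ be open, and let $q\ge1$. Suppose that $V$ is an open subset of both $M$ and $\tilde M$, and that $\ell$ is a smooth CR function on $V$ such that:
\begin{enumerate}
\item[(i)] $\tau=-\re\ell$ is a proper map from $V$ to $[0,8)$;
\item[(ii)] there is a compact set $A\subset\{\tau<1\}$ such that $M\setminus A$ is an open subset of $M'$.
\end{enumerate}
If $M'\cap U$ and $\tilde M\cap U$ satisfy $(H_q)$, then so does $M\cap U$.
\end{lem}

\begin{proof}
Write $\Omega$, $\Omega'$ and $\tilde\Omega$ for the three intersections with $U$. For $j=1,2,6$, let $\chi_j$ be a smooth function of $\tau$ with values in $[0,1]$, equal to $1$ for $\tau\le j$ and to $0$ for $\tau\ge j+1$. Forms supported in $\{\tau\le7\}$ can be transferred between $\Omega$ and $\tilde\Omega$ by extension by zero. Forms supported in $M\setminus\{\tau<1\}$ can likewise be transferred between $\Omega$ and $\Omega'$.

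Let $f\in\cD_q(\Omega)$ with $\|f\|=1$, and let $k$ be large. Constants $C$ are independent of $k$ and $f$. We write $E$ for any quantity bounded by $C_k\|\db f\|$. Note that $|e^{k\ell}|=e^{-k\tau}\le1$, and that multiplication by $e^{\pm k\ell}$ commutes with $\db$.

First we remove $f$ near $A$. On $\tilde\Omega$, write $\chi_6e^{k\ell}f=\db u_1+v_1$ with
\[
\|u_1\|\le C,\qquad\|v_1\|\le Ce^{-6k}+E .
\]
Put
\begin{equation}\label{E:f1}
f_1=f-\db(\chi_2e^{-k\ell}u_1)-\chi_2e^{-k\ell}v_1=(1-\chi_2)f-\db\chi_2\wedge e^{-k\ell}u_1 .
\end{equation}
This form vanishes for $\tau\le2$, and $\db f_1=(1-\chi_2)\db f-\db\chi_2\wedge e^{-k\ell}v_1$. Hence
\[
\|f_1\|\le Ce^{3k},\qquad\|\db f_1\|+\|\chi_2e^{-k\ell}v_1\|\le Ce^{-3k}+E .
\]

Next we solve on $\Omega'$. There $f_1=\db u_2+v_2$ with
\[
\|u_2\|\le Ce^{3k},\qquad\|v_2\|\le Ce^{-3k}+E .
\]
Multiply by $1-\chi_1$ and return to $\Omega$. This gives
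\begin{equation}\label{E:f2}
f_1=\db\bigl((1-\chi_1)u_2\bigr)+(1-\chi_1)v_2+f_2,\qquad f_2=\db\chi_1\wedge u_2 .
\end{equation}
The form $f_2$ is supported in $\{1\le\tau\le2\}$. Since $f_1$ vanishes there, $\db f_2=\db\chi_1\wedge v_2$.

Finally we use the opposite weight. On $\tilde\Omega$, write $e^{-k\ell}f_2=\db u_3+v_3$ with
\[
\|u_3\|\le Ce^{5k},\qquad\|v_3\|\le Ce^{-k}+E .
\]
Multiplying by $\chi_6e^{k\ell}$ gives, on $\Omega$,
\begin{equation}\label{E:f3}
f_2=\db(\chi_6e^{k\ell}u_3)-\db\chi_6\wedge e^{k\ell}u_3+\chi_6e^{k\ell}v_3 .
\end{equation}
The middle term has norm at most $Ce^{-6k}e^{5k}$.

Together, \eqref{E:f1}, \eqref{E:f2} and \eqref{E:f3} give $f=\db u+v$ with
\[
\|u\|\le C_k,\qquad\|v\|\le Ce^{-k}+C_k\|\db f\| .
\]
Fix $k$ so that $Ce^{-k}\le1/4$, and apply Lemma~\ref{L:iterate}.
\end{proof}

\section{Proofs of the theorems}\label{S:PI}

\begin{proof}[Proof of Theorem~\ref{B}]
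The first statement is Proposition~\ref{P:obstruction}. The existence of a noncharacteristic boundary point with distinct eigenvalues is an open condition on $\Omega$. It is also dense. Indeed, in the coordinates of a formal embedding at a noncharacteristic point, add to $\varrho$ a small Hermitian quadratic form multiplied by a cutoff. This produces any sufficiently small change of the Levi form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Section~\ref{S:NL}, $U$ is defined in $W_{-\e_0}$. Suppose that the set of $t$ for which $U$ extends to $W_t$ had a finite infimum $t_0$. By Lemma~\ref{L:unique} the extensions are compatible, so $U$ extends to $W_{t_0}$.

Proposition~\ref{P:extend} gives a germ of an extension at each point of the compact set $\{r=t_0\}$. By Lemma~\ref{L:unique}, these germs and $U$ form a continuous section over $\{t_0\le r<\e_0\}$. The section extends to a neighborhood, and this contains $W_t$ for some $t<t_0$. This is a contradiction, so $U$ extends to all of $D^+$.

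Uniqueness follows from Lemmas~\ref{L:local} and~\ref{L:unique}. The singular points are discrete, so only finitely many lie in $\overline D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $Z\subset\overline D$ be the finite set consisting of the singular points of $U$ and the critical points of $r$. Put $M_t=\{r=t\}$, and call $t\le0$ \emph{admissible} if $M_t\cap Z=\emptyset$. The value $0$ is admissible, and only finitely many values are not.

For $t<\min r$ the set $M_t\cap U$ is empty, so it satisfies $(H_q)$. By compactness it is enough to prove the following claim. Every $t_0\le0$ has a neighborhood $I$ such that, for admissible $t',t\in I$, if $M_{t'}\cap U$ satisfies $(H_q)$ then so does $M_t\cap U$.

For $x\in M_{t_0}$, let $b_x$ be the holomorphic quadratic polynomial with $b_x(x)=0$ such that $r-t_0-\re b_x$ is a positive Hermitian form in $z-x$ up to third order. Choose $\rho=\rho_x$ so small that the following hold near $\overline B(x,2\rho)$.
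\begin{itemize}
\item $U=h^{-1}(G)$, where $dh\ne0$ except possibly at $x$, and $dh(x)\neq0$ unless $x\in Z$.
\item There is no point of $Z$ other than possibly $x$.
\item $r-\re b_x$ has positive definite real Hessian, and
\begin{equation}\label{E:levi}
c_1|z-x|^2\le r-t_0-\re b_x\le c_2|z-x|^2 .
\end{equation}
\end{itemize}
Put $d=c_1\rho^2/10$, and define $\rho'=\rho'_x$ by $c_2\rho'^2=d/2$.

Cover $M_{t_0}$ by finitely many balls $B(x_j,\rho'_{x_j})$, $1\le j\le m$. Let $\psi_j$ be a subordinate partition of unity near $M_{t_0}$, with $\psi_j\ge0$ and $\sum\psi_j\le1$ everywhere. Each point of $Z\cap M_{t_0}$ is one of the centers, and near it the corresponding $\psi_j$ equals $1$ while the others vanish. Define
\[
r_j=r-t'-(t-t')\sum_{i\le j}\psi_i,\qquad M^j=\{r_j=0\}.
\]
If $I$ is short, then $M^0=M_{t'}$, $M^m=M_t$, and each $r_j$ is as close to $r-t_0$ in $C^2$ as we please. Near a point of $Z\cap M_{t_0}$, the function $r_j$ is $r-t$ or $r-t'$. So each $M^j$ is a smooth compact hypersurface which misses $Z$.

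We apply Lemma~\ref{L:move} with $M=M^j$ and $M'=M^{j-1}$. Put $x=x_j$. We may assume that $|r_j-(r-t_0)|\le d/8$. Let
\[
\ell=\frac{b_x}{d}-\frac18,\qquad\tau=-\re\ell,\qquad V=M^j\cap B(x,\rho)\cap\{\tau<8\}.
\]
By \eqref{E:levi}, on $M^j\cap B(x,\rho)$ we have
\[
c_1|z-x|^2/d\le\tau\le c_2|z-x|^2/d+1/4 .
\]
This gives (i). It also gives (ii), with $A=M^j\cap\supp\psi_j$.

It remains to construct $\tilde M$. Let $\kappa_0\ge0$ be a smooth convex function which vanishes exactly on $\overline B(x,\rho)$. For large $\mu$, the function $\tilde r=r_j+\mu\kappa_0$ is positive on $\partial B(x,2\rho)$. By Sard's theorem applied to $-r_j/\kappa_0$, we can choose $\mu$ so that $0$ is a regular value of $\tilde r$ in this ball.

Then $\tilde M=\{\tilde r=0\}\cap B(x,2\rho)$ is a model hypersurface, with $b=b_x$. It contains $V$ as an open subset. Also $dh\ne0$ on $\tilde M$, since $\tilde r(x)=r_j(x)\ne0$ if $x\in Z$. By Proposition~\ref{P:model}, $\tilde M\cap U$ satisfies $(H_q)$.

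Lemma~\ref{L:move} therefore passes $(H_q)$ from $M^{j-1}\cap U$ to $M^j\cap U$. After $m$ steps the claim follows. The statement about $\boxb$ is Lemma~\ref{L:hilbert}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The implication (b)$\Rightarrow$(a) is trivial. If (a) holds, Theorem~\ref{B} gives $\lambda_1=\dots=\lambda_{n-1}$, which is (c). Theorem~\ref{C} gives (c)$\Rightarrow$(d). A Levi-flat filling is fibred and has no singular point on $M$, so Theorem~\ref{D} gives (d)$\Rightarrow$(b).
\end{proof}

\begin{rem}\label{R:dense}
In the unit sphere let $\Omega=\{|z_1||z_2|^\alpha>c\}$, where $\alpha>0$ is irrational and $c>0$ is small. The same inequality defines a Levi-flat filling, with $h=-i(\log z_1+\alpha\log z_2-\log c)$. So $\boxb$ is invertible for $1\le q\le n-2$.

The CR orbits of $S$ are given by $\arg z_1+\alpha\arg z_2=\mathrm{const}$, and each is dense in $S$. A function $w$ as in (A1) would map $S$ into a smooth real curve. It would then be constant on the orbits, and hence on $S$. This would force $dw=0$ along $S$, so (A1) fails.
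\end{rem}

\begin{rem}\label{R:LN}
Suppose that $\C\mathbb P^n$, $n\ge3$, contained a compact connected real-analytic Levi-flat hypersurface. The cone over one of its sides would be a Levi-flat open set in $\C^{n+1}\setminus\{0\}$. Apply Theorem~\ref{C} to its trace on the unit sphere. By Lemma~\ref{L:unique}, the cone would have the form $\{\im h<0\}$ near the origin. Then $h$ would be real, and hence equal to $h(0)$, on every complex line in the boundary of the cone. So $h$ would be constant, which is impossible.
\end{rem}

\appendix
\section{Functional Analysis}\label{S:ER}

\begin{lem}\label{L:iterate}
Suppose that every $f\in\cD_q(\Omega)$ can be written as $f=\db u+v$ with $\|u\|\le C\|f\|$ and $\|v\|\le\frac14\|f\|+C\|\db f\|$. Then $\Omega$ satisfies $(H_q)$.
\end{lem}

\begin{proof}
Put $f_0=f$. As long as $\|f_j\|>4C\|\db f\|$, use the hypothesis to write $f_j=\db u_j+f_{j+1}$. Then $\db f_{j+1}=\db f$ and $\|f_{j+1}\|\le\frac12\|f_j\|$. So $u=\sum u_j$ has norm at most $2C\|f\|$. If the process stops at $f_j$, take $v=f_j$. Otherwise take $v=0$.
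\end{proof}

\begin{lem}\label{L:hilbert}
Let $p=2$. If $\Omega$ satisfies $(H_q)$, then $\boxb$ has a bounded inverse in degree $q$. If $\boxb$ is Fredholm in degree $q$, and $\Pi$ is the orthogonal projection onto its kernel, then every $f\in\cD_q(\Omega)$ can be written as $f=\db u+v+\Pi f$ with $\|u\|\lesssim\|f\|$ and $\|v\|\lesssim\|\db f\|$.
\end{lem}

\begin{proof}
Assume $(H_q)$, and let $f=\db u+v$ lie in the domain of $\boxb$. Then
\[
\|f\|^2=(u,\db^*f)+(v,f)\lesssim\|f\|\bigl(\|\db^*f\|+\|\db f\|\bigr).
\]
So $\|f\|^2\lesssim(\boxb f,f)$, and the self-adjoint operator $\boxb$ is invertible.

Now let $\boxb$ be Fredholm, with partial inverse $\mathcal N$. Put $u=\db^*\mathcal Nf$ and $v=\db^*\db\mathcal Nf$. Then $f=\db u+v+\Pi f$ and $\|u\|\lesssim\|f\|$. The form $v$ is orthogonal to the kernel of $\boxb$, and it satisfies $\db^*v=0$ and $\db v=\db f$. Since $\boxb$ has a spectral gap above zero, $\|v\|\lesssim\|\db f\|$.
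\end{proof}

\end{document}
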